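\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HNA}{\mathbf{H}^{\rm NA}}
\newcommand{\LNA}{\mathbf{L}^{\rm NA}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\tbeta}{\tilde{\beta}}
\newcommand{\DHM}{{\rm DH}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
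\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Optimal degenerations of Fano varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for a log Fano pair in characteristic $p>0$ with positive $\alpha$-invariant, the $\HNA$-functional has a unique minimizing valuation, and that this valuation is quasi-monomial. A finitely generated valuation is the minimizer exactly when the normalization of its central fibre is K-semistable. These results hold in every dimension, without resolution of singularities or the minimal model program. We prove that the minimizer is finitely generated for surfaces, and for threefolds when $p>5$. For every $p\ge3$ we construct a $\bQ$-Fano variety whose optimal degeneration is not normal. So the uniqueness part of a conjecture of Han-Li holds in positive characteristic, while its speciality part fails. The main tool is an inequality for Wronskians that detects log discrepancies.
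\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex Fano manifold. By Chen-Sun-Wang \cite{CSW}, the limit of the K\"ahler-Ricci flow is reached from $X$ by two algebraic degenerations. By Dervan-Sz\'ekelyhidi \cite{DS}, the first one minimizes the $\HNA$-functional, which goes back to \cite{TZZZ}. Han-Li \cite{HL} studied this step through a function on the space of real valuations. For a log Fano pair $(X,\Delta)$ with anticanonical ring $R$, it is
\[
\tbeta(v)=A_{X,\Delta}(v)+\log\int_\bR e^{-\lambda}\,\DHM_v(d\lambda),
\]
where $A_{X,\Delta}$ is the log discrepancy and $\DHM_v$ is the Duistermaat-Heckman probability measure. They proved that a $\bQ$-Fano variety has at most one minimizing special $\bR$-test configuration, and that the central fibre of such a minimizer is K-semistable \cite[Theorem 1.2]{HL}. They also proposed:

\begin{conj}[{\cite[Conjecture 4.10]{HL}}]\label{conj}
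The function $\tbeta$ has exactly one minimizer $v_*$. Moreover $v_*$ is special: $\gr_{v_*}R$ is finitely generated and defines a normal log Fano degeneration.
\end{conj}

In characteristic zero this was proved by Blum-Liu-Xu-Zhuang \cite{BLXZ}. Their theorem was extended to other convex weights by Wang \cite{Wang}, and to log Fano fibration germs by Han-Miao-Qi-Wang-Zhang \cite{HMQWZ}. These works rely on vanishing theorems, the minimal model program (MMP) and the boundedness of complements, and all of them assume characteristic zero.

In this paper the ground field $k$ is algebraically closed of characteristic $p>0$. Let $X$ be a normal projective variety of dimension $n\ge1$, and let $\Delta$ be an effective $\bQ$-divisor such that $L=-(K_X+\Delta)$ is $\bQ$-Cartier and ample. Set
\[
h(X,\Delta)=\inf_v\tbeta(v),\qquad \alpha(X,\Delta)=\inf_v\frac{A_{X,\Delta}(v)}{T(v)},
\]
where $v$ ranges over non-trivial divisorial valuations and $T(v)$ is the maximal vanishing order of $L$ along $v$. The condition $\alpha(X,\Delta)>0$ implies that the pair is klt. It holds for every klt pair with a log resolution, and for every strongly $F$-regular pair (Proposition \ref{prop-alpha}). In particular it holds for all smooth Fano varieties. Our first result shows that it is exactly the condition under which the minimization problem can be solved.

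\begin{thm}\label{thm-main}
We have $h(X,\Delta)>-\infty$ if and only if $\alpha(X,\Delta)>0$. In this case:
\begin{enumerate}
\item $\tbeta$ has a unique minimizer $v_*$ among all real valuations. It is quasi-monomial and $\tbeta(v_*)=h(X,\Delta)$.
\item The filtration $\cF_{v_*}$ minimizes $\HNA$ among all filtrations, with value $h(X,\Delta)$. Every minimizing filtration is equivalent to a shift of $\cF_{v_*}$. A minimizing special $\bR$-test configuration is equal to such a shift.
\end{enumerate}
\end{thm}

If $v$ is quasi-monomial and $\gr_vR$ is finitely generated, the normalization $W$ of $\Proj\gr_vR$ carries a natural boundary $\Delta_W\ge0$ and a torus action with a distinguished vector $\xi$ (see section \ref{sec-initial}). For a special $\bR$-test configuration of a $\bQ$-Fano variety, $W$ is the central fibre and $\Delta_W=0$. We use the valuative definition of K-semistability (Definition \ref{def-Kss}).

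\begin{thm}\label{thm-semi}
Assume $\alpha(X,\Delta)>0$, and let $v$ be quasi-monomial with $\gr_vR$ finitely generated. Then $v=v_*$ if and only if $(W,\Delta_W,\xi)$ is K-semistable. In this case $(W,\Delta_W)$ is a log Fano pair with $\alpha(W,\Delta_W)>0$.
\end{thm}

Theorems \ref{thm-main} and \ref{thm-semi} extend \cite[Theorem 1.2]{HL} to positive characteristic in every dimension. The next two results concern the second half of Conjecture \ref{conj}.

\begin{thm}\label{thm-fg}
Let $(X,\Delta)$ be a klt log Fano pair with $n\le2$, or with $n=3$ and $p>5$. Then $\gr_{v_*}R$ is finitely generated. Hence there is exactly one finitely generated quasi-monomial valuation whose normalized central fibre is K-semistable.
\end{thm}

\begin{thm}\label{thm-example}
For every $p\ge3$ there is a $\bQ$-Fano variety $X$ of dimension $2p+2$, with $\alpha(X)>0$, such that $v_*$ is divisorial, $\gr_{v_*}R$ is finitely generated, and $\Proj\gr_{v_*}R$ is not normal. In particular no special $\bR$-test configuration of $X$ minimizes $\HNA$.
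\end{thm}

Outside the range of Theorem \ref{thm-fg} we do not prove finite generation. We reduce it to one standard consequence of the MMP, stated as $({\rm F}_n)$ in section \ref{sec-fg}. We do not decide whether klt implies $\alpha>0$ when no log resolution is known, and we do not treat the polystable step.

Our method is to encode log discrepancies by multilinear algebra. The Wronskians of $(X,\Delta)$ are multilinear operations on $R$, and a valuation $v$ loses at most a fixed multiple of $A_{X,\Delta}(v)$ under each of them. We call a filtration $a$-admissible if it satisfies the same estimates with the constant $a$. Conversely, we show that an $a$-admissible filtration is dominated by a shift $\cF_w(c)$ with $A_{X,\Delta}(w)+c\le a$ (Proposition \ref{prop-key}). Admissibility is preserved by geodesics, by specialization and by initial term degeneration, so each of these constructions produces new valuations.

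Several ideas come from earlier work. The formula for $A_{X,\Delta}$ is Temkin's K\"ahler seminorm \cite{Tem}; see \cite{Can} for another approach in characteristic $p$. Wronskians with Hasse derivatives are classical for curves \cite{SV}. Proposition \ref{prop-key} adapts Berkovich's construction of multiplicative seminorms \cite[Theorem 1.2.1]{Berk}. Uniqueness through geodesics follows \cite{XZ21,BLXZ}, existence through limits of filtrations follows \cite{BlJ}, and section \ref{sec-initial} follows the plan of \cite[section 5]{HL}. That Frobenius detects Abhyankar valuations is due to Datta-Smith \cite{DaS}. Higher rank finite generation in characteristic zero was proved in \cite{LXZ,XZ25}, and we use Diophantine approximation as in \cite{LX,LXZ}. The example is built on Totaro's varieties \cite{Tot}, which Bernasconi \cite{Bern} used to produce non-normal plt centres.

The following table compares the tools for the main steps.

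\renewcommand{\arraystretch}{1.3}
\begin{center}\small
\begin{tabular}{|l|l|l|}
\hline
Step & Characteristic zero & This paper\\ \hline
Uniform approximation & multiplier ideals & $p$-bases\\ \hline
Convexity & summation formula & Wronskians\\ \hline
Quasi-monomiality & bounded complements & Taylor expansion\\ \hline
Finite generation & special complements, MMP & finite determinacy, $({\rm F}_n)$\\ \hline
\end{tabular}
\end{center}

\section{Preliminaries}

\subsection{Some notations}

Fix $r>0$ such that $rL$ is Cartier and
\[
R=\bigoplus_{m\in r\bN}R_m,\qquad R_m=H^0(X,mL),
\]
is generated by $R_r$. Set $N_m=\dim R_m$, $V=L^n$ and $K=k(X)$. All degrees are multiples of $r$, and $q$ always denotes a power of $p$.

Let $\Val(X)$ be the space of real valuations of $K/k$, with the topology of pointwise convergence. We count the trivial valuation as divisorial. For a rational section $s$ of $mL$ we put $v(s)=v(s/\sigma^{m/r})$, where $\sigma\in R_r$ does not vanish at the centre of $v$. This is continuous in $v$. Set $T(v)=\sup v(s)/m$ over $0\ne s\in R_m$, $m>0$. For every $\bQ$-Cartier divisor $D$ there is a constant $C$ with $|v(D)|\le C\,T(v)$ for all $v$.

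A valuation of any rank is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field add up to $n$. Since $k$ is perfect, the theorem of Knaf-Kuhlmann reads as follows.

\begin{thm}[{\cite[Theorem 1.1]{KnK}}]\label{thm-KK}
Let $\nu$ be an Abhyankar valuation of $K/k$ of rational rank $\rho$, and let $\Lambda$ be a finite set of nonzero elements of its valuation ring. Then $\nu$ is centred at a smooth point $y$ of codimension $\rho$ on a variety with function field $K$, and $\cO_y$ has regular parameters $x_1,\dots,x_\rho$ in which every element of $\Lambda$ is a unit times a monomial.
\end{thm}

We always choose $\Lambda$ so that its values generate the value group and $\cO_y$ dominates a local ring of $X$. Then the $\nu(x_i)$ are $\bQ$-linearly independent. Every element of $\cO_y$ is a finite sum of units times distinct monomials, so $\nu$ is monomial. Thus the real Abhyankar valuations are the quasi-monomial ones.

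\subsection{Filtrations and the $\HNA$-functional}

We describe a filtration $\cF$ by its order function $\ord_\cF:R_m\to\bR\cup\{+\infty\}$, with $\cF^\lambda R_m=\{\ord_\cF\ge\lambda\}$. It is invariant under $k^*$ and satisfies
\begin{equation}\label{eq-filt}
\begin{split}
\ord_\cF(s+s')&\ge\min\{\ord_\cF(s),\ord_\cF(s')\},\\
\ord_\cF(ss')&\ge\ord_\cF(s)+\ord_\cF(s').
\end{split}
\end{equation}
We also require $\ord_\cF(0)=+\infty$, and $|\ord_\cF(s)|\le Cm$ for $0\neq s\in R_m$. The shift $\cF(c)$ has order function $\ord_\cF+c\deg$. A valuation with $T(v)<\infty$ defines a filtration $\cF_v$. If $\ord_\cF$ is additive on products, then $\cF=\cF_v(c)$, where $v(s/s')=\ord_\cF(s)-\ord_\cF(s')$. This applies to special $\bR$-test configurations, whose graded rings are domains.

A basis of $R_m$ is \emph{adapted} to $\cF$ if every $\cF^\lambda R_m$ is spanned by a part of it. Any two filtrations have a common adapted basis. For adapted bases $(s_i)$, the measures $N_m^{-1}\sum_i\delta_{\ord_\cF(s_i)/m}$ converge weakly to a probability measure $\DHM_\cF$ \cite{BC}. As in \cite{HL}, set
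\begin{gather*}
\bfQ(\cF)=\int e^{-\lambda}\DHM_\cF,\qquad
\phi_\cF(v)=\sup_{s\ne0}\frac{\ord_\cF(s)-v(s)}{\deg s},\\
\LNA(\cF)=\inf_{v\text{ divisorial}}\big(A_{X,\Delta}(v)+\phi_\cF(v)\big),\qquad
\HNA=\LNA+\log\bfQ .
\end{gather*}
We write $\bfQ(v)$ for $\bfQ(\cF_v)$. Among all bases, the adapted ones minimize $\sum_ie^{-\ord_\cF(s_i)/m}$.

Using common adapted bases, put
\[
d_1(\cF,\cF')=\limsup_m\frac1{mN_m}\sum_i|\ord_\cF(s_i)-\ord_{\cF'}(s_i)|.
\]
This is a pseudo-distance (see \cite{BoJ1}). Filtrations at distance zero are \emph{equivalent}.

\begin{lem}\label{lem-elem}
Let $v,w$ be valuations with $T(v),T(w)<\infty$.
\begin{enumerate}
\item For $0<t\le T(v)$ we have $(t/T(v))^n\le\DHM_v([0,t])\le nt/T(v)$.
\item Suppose $\ord_\cF\ge v$, and $\ord_\cF(s)\ge v(s)+\gamma$ for some $0\ne s\in R_m$ and $0<\gamma\le m$. Then
\[
\log\bfQ(\cF)\le\log\bfQ(v)-\frac{e^{-T(v)-1}}{n+1}\cdot\frac\gamma m .
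\]
\item If $\cF_v$ is equivalent to $\cF_w(c)$, then $v=w$ and $c=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $\sigma\in R_r$ with $v(\sigma)=0$. On the nonzero elements of $\sigma^{(M-j)/r}R_j\subset R_M$ we have $v\le jT(v)$, which gives the lower bound. For $s\in R_m$ we have $v\ge jv(s)$ on $s^jR_{M-jm}$. Taking $v(s)/m$ close to $T(v)$ gives $\DHM_v((t,\infty))\ge(1-t/T(v))^n$.

(2) Choose a basis $(s_i)$ of $R_M$ adapted to $v$ and to the flag $(s^jR_{M-jm})_j$. If $s^{j_i}$ is the largest power of $s$ dividing $s_i$, then $\ord_\cF(s_i)\ge v(s_i)+j_i\gamma$. Since $j_i\gamma\le M$,
\[
e^{-v(s_i)/M}-e^{-\ord_\cF(s_i)/M}\ge e^{-T(v)-1}j_i\gamma/M .
\]
Now use $\sum_ij_i=\sum_{j\ge1}N_{M-jm}\sim MN_M/((n+1)m)$ and $\bfQ(v)\le1$.

(3) The function $\mu=w+c\deg-v$ is additive on products. Fix $\eta>0$. Let $U_M\subset R_M$ be spanned by the vectors of a common adapted basis with $|\mu|\le\eta M$. It has codimension $o(N_M)$, and $|\mu|\le\eta M$ on $U_M\setminus0$. For $0\ne s\in R_m$ and $j\gg1$, the subspaces $s^jU_{jm}$ and $U_{2jm}$ have a common nonzero element. Hence $|\mu(s)|\le3\eta m$, and so $\mu=0$.
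\end{proof}

\subsection{Log discrepancies and Taylor expansions}

A \emph{coordinate system} is a separating transcendence basis $x=(x_1,\dots,x_n)$ of $K/k$. Write $\dlog x=\bigwedge_idx_i/x_i$, and regard $b_x=(\dlog x)^{\otimes r}$ as a rational section of $r(K_X+\Delta)=-rL$. Following \cite{Tem}, define
\begin{equation}\label{eq-A}
\begin{split}
A(v)=A_{X,\Delta}(v)&=\sup_x\big(-v(b_x)/r\big),\\
\delta_x(v)=A(v)+v(b_x)/r&=\sup_y\big(-v(\dlog y/\dlog x)\big)\ge0 .
\end{split}
\end{equation}
If $A(v)<\infty$, then $\inf_x\delta_x(v)=0$. If $A(v)=\infty$, we set $\tbeta(v)=+\infty$. The definition applies to any pair, also with a non-effective boundary. If $\pi:X\to X'$ is dominant, generically finite and separable, and $K_X+\Delta=\pi^*(K_{X'}+\Delta')$, then every coordinate system of $X'$ is one of $X$. Therefore
\begin{equation}\label{eq-cover}
A_{X,\Delta}(v)\ge A_{X',\Delta'}(v|_{k(X')}).
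\end{equation}

Let $\partial^{(a)}$, $a\in\bN^n$, be the Hasse derivatives with respect to $x$. Put $\theta^{(a)}=x^a\partial^{(a)}$ and $\theta_i=x_i\partial/\partial x_i$. The Taylor map
\[
\tau:K\to K[[Z_1,\dots,Z_n]],\qquad\tau(f)=\sum_a\theta^{(a)}(f)Z^a,
\]
is the unique $k$-algebra homomorphism that is the identity modulo $(Z)$ and sends $x_i$ to $x_i(1+Z_i)$.

\begin{lem}\label{lem-taylor}
Write $\delta=\delta_x(v)$ and let $f\in K$.
\begin{enumerate}
\item $v(\theta_if)\ge v(f)-\delta$. Conversely, if $v(\theta_ig)\ge v(g)-\epsilon$ for all $i$ and $g$, then $\delta\le n\epsilon$.
\item If $f=\sum_bx^bg_b^q$ with $0\le b_i<q$, then $v(x^bg_b^q)\ge v(f)-n(q-1)\delta$.
\item $v(\theta^{(a)}f)\ge v(f)-np|a|\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\dlog y/\dlog x=\det(\theta_iy_j/y_j)$. For the first claim let $y$ be $x$ with $x_i$ replaced by $f$. For the second, expand the determinant.

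(2) For $q=p$, the projection onto $x^bK^p$ is $\prod_i(1-(\theta_i-b_i)^{p-1})$, which has degree $n(p-1)$ in the $\theta_i$. For general $q$, apply this case to the $g_b$ repeatedly. The total loss is at most $n(p-1)\delta(1+p+\dots+q/p)$.

(3) For $a\ne0$ choose $q$ with $\max_ia_i<q\le p|a|$. Then $\theta^{(a)}$ acts on $x^bK^q$ by the scalar $\binom ba$, so (2) applies.
\end{proof}

We call $x$ \emph{adapted} to $v$ if it is an \'etale coordinate system near the centre of $v$ on some model of $K$, and $v$ is monomial in the $x_i$. Every quasi-monomial valuation has adapted coordinates. For these the $\theta_i$ preserve the valuation ideals, so
\begin{equation}\label{eq-adapted}
\delta_x(v)=0,\qquad A(v)=-v(b_x)/r .
\end{equation}
In particular \eqref{eq-A} is the usual log discrepancy when $v$ is divisorial.

Lemma \ref{lem-taylor} also gives an Izumi type estimate. Let $Y$ be smooth of dimension $n$, and let $x$ be local coordinates at a closed point in the closure of the centre of $v$. If $x^a$ occurs in the expansion of a regular function $f$, then $\partial^{(a)}f$ is a unit. Hence
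\begin{equation}\label{eq-izumi}
v(f)\le v(x^a)+np|a|\Big(A_Y(v)-\sum_iv(x_i)\Big)\le np|a|\,A_Y(v).
\end{equation}

The next lemma involves only the field $K$. It is proved in the appendix.

\begin{lem}\label{lem-approx}
Let $\epsilon>np\,\delta_x(v)$ be rational. Every neighbourhood of $v$ contains a $\bQ$-valued divisorial valuation $v'$ with $v'(\theta_if)\ge v'(f)-\epsilon$ for all $i$ and $f$.
\end{lem}

For such $v'$ we have $A(v')\le n\epsilon-v'(b_x)/r$. So every $v$ with $A(v)<\infty$ is a limit of divisorial valuations $v'$ with $\limsup A(v')\le A(v)$.

\begin{prop}\label{prop-alpha}
Write $\alpha=\alpha(X,\Delta)$.
\begin{enumerate}
\item If $\alpha\le0$, then $h(X,\Delta)=-\infty$.
\item If $\alpha>0$, then $A\ge\alpha T$ on $\Val(X)$. Moreover $\tbeta$ is bounded below, and $A$ and $T$ are bounded on its sublevel sets.
\item $\alpha>0$ if and only if every effective Cartier divisor has positive log canonical threshold. This holds if $(X,\Delta)$ is klt and has a log resolution, or is strongly $F$-regular.
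\end{enumerate}
\end{prop}

\begin{proof}
(1) If $T(v)=1$ and $A(v)\le\epsilon$, Lemma \ref{lem-elem}(1) gives $\tbeta(v/\epsilon)\le1+\log(n\epsilon)$.

(2) The inequality $A(v)\ge\alpha v(s)/m$ passes from divisorial valuations to all valuations by approximation. By Lemma \ref{lem-elem}(1), we have $\tbeta(v)\ge A(v)-1-n\log\max\{1,T(v)\}$.

(3) Necessity follows from $v(D)\le C\,T(v)$. Conversely, take a finite separable $\pi:X\to\bP^n$ with $\pi^*\cO(1)=rL$, and let $D=K_X+\Delta-\pi^*K_{\bP^n}\ge0$. A section divides its norm. So \eqref{eq-izumi} on $\bP^n$ and \eqref{eq-cover} give $T(v)\le C(A(v)+v(D))$, which proves sufficiency. If $Y$ is a log resolution of a klt pair, then $A\ge cA_Y$ with $c>0$, and \eqref{eq-izumi} applies on $Y$. If $(X,\Delta)$ is strongly $F$-regular, then so is $(X,\Delta+\epsilon D)$ for small $\epsilon$, and this pair is klt by \cite{HW}.
\end{proof}

\section{$\HNA$-invariant and Wronskians}

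\subsection{Admissible filtrations}

For $\ell\ge1$ set
\[
d_\ell=\binom{n+\ell}{n},\qquad e_\ell=\binom{n+\ell}{n+1}=\frac{\ell\,d_\ell}{n+1}.
\]
There are $d_\ell$ multi-indices $a\in\bN^n$ with $|a|\le\ell$, and their $i$-th entries add up to $e_\ell$. We only use $\ell$ divisible by $r(n+1)$, so that $r\mid e_\ell$.

On the smooth locus of $X$, the bundle of $\ell$-jets of $mL$ is filtered with quotients ${\rm Sym}^j\Omega_X\otimes\cO(mL)$, $0\le j\le\ell$. Its determinant is therefore $d_\ell mL+e_\ell K_X$. Since $X$ is normal and $\Delta\ge0$, the exterior product of jets defines a $k$-multilinear map
\[
\Wr_\ell:R_m^{d_\ell}\longrightarrow H^0(X,d_\ell mL+e_\ell K_X)\subset R_{d_\ell m-e_\ell}.
\]
For any coordinate system $x$ and any $s_j=f_j\sigma^{m/r}$,
\begin{equation}\label{eq-Wr}
\Wr_\ell(s_1,\dots,s_{d_\ell})=\det\big(\theta^{(a)}f_j\big)_{|a|\le\ell,\,j}\cdot\sigma^{d_\ell m/r}\,b_x^{e_\ell/r}.
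\end{equation}

\begin{defn}
Let $a\in\bR$. A filtration $\cF$ is $a$-admissible if for all $\ell$, $m$ and $s_j\in R_m$,
\begin{equation}\label{eq-adm}
\ord_\cF\Wr_\ell(s_1,\dots,s_{d_\ell})\ge\sum_j\ord_\cF(s_j)-a\,e_\ell .
\end{equation}
\end{defn}

By multilinearity, it is enough to check \eqref{eq-adm} on spanning sets of the spaces $\cF^\lambda R_m$.

\begin{lem}\label{lem-adm}
Let $v_1,\dots,v_N$ be valuations on which $A$ and $T$ are finite, and let $c_i>0$. Then
\begin{equation}\label{eq-geod}
\cF^\lambda R_m={\rm Span}\Big\{s\in R_m;\ \sum_ic_iv_i(s)\ge\lambda\Big\}
\end{equation}
defines a $\sum_ic_iA(v_i)$-admissible filtration. In particular $\cF_v$ is $A(v)$-admissible.
\end{lem}

\begin{proof}
By \eqref{eq-Wr}, Lemma \ref{lem-taylor}(3) and $v(b_x)\ge-rA(v)$,
\[
v\big(\Wr_\ell(s_1,\dots,s_{d_\ell})\big)\ge\sum_jv(s_j)-n^2p\,e_\ell\,\delta_x(v)-e_\ell A(v).
\]
Let $\delta_x(v)\to0$. The general case follows by adding the resulting inequalities for the $v_i$, with coefficients $c_i$.
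\end{proof}

\subsection{From admissible filtrations to valuations}

The homogenization of $\cF$ is $\chi_\cF(s)=\lim_j\ord_\cF(s^j)/j\ge\ord_\cF(s)$. It satisfies \eqref{eq-filt}, as one sees from $(s+s')^q=s^q+s'^q$. Fix a nonzero section $t_0$ of positive degree that vanishes on ${\rm Sing}\,X\cup{\rm Supp}\,\Delta$.

\begin{prop}\label{prop-key}
Let $\cF$ be $a$-admissible, and let $t\ne0$ be a homogeneous multiple of $t_0$. There exist $w\in\Val(X)$ and $c\in\bR$ such that
\[
\chi_\cF\le w+c\deg,\qquad\chi_\cF(t)=w(t)+c\deg t,\qquad A(w)+c\le a .
\]
If $\alpha(X,\Delta)>0$, it follows that
\begin{equation}\label{eq-key}
\tbeta(w)\le a+\log\bfQ(\cF).
\end{equation}
\end{prop}

\begin{proof}
{\it Step 1.} For $s_0,\dots,s_n\in R_m$, let $J(s)\in R_{r((n+1)m-1)}$ be the $r$-th power of the exterior product of their $1$-jets. It is nonzero exactly when $x=(s_i/s_0)_{i\ge1}$ is a coordinate system, and then $J(s)=(s_0\cdots s_n)^rb_x$. We claim that $\chi=\chi_\cF$ satisfies
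\begin{equation}\label{eq-J}
\frac1r\chi(J(s))\ge\sum_{i=0}^n\chi(s_i)-a .
\end{equation}
Assume $J(s)\neq0$. Apply $\Wr_\ell$ to the $d_\ell$ monomials of degree $\ell$ in $s_0,\dots,s_n$. The matrix $(\partial^{(b')}x^b)_{b,b'}$ is unitriangular, so the result is $\pm J(s)^{e_\ell/r}$. Given $\eta>0$, there is $C$ with $\ord_\cF(s_i^j)\ge j(\chi(s_i)-\eta)-C$ for all $i,j$. Each $s_i$ has total exponent $e_\ell$ in these monomials. Hence \eqref{eq-adm} gives
\[
\frac{e_\ell}r\chi(J(s))\ge e_\ell\sum_i(\chi(s_i)-\eta)-(n+1)Cd_\ell-ae_\ell .
\]
Since $d_\ell/e_\ell\to0$, the claim follows.

{\it Step 2.} Consider functions $\psi\ge\chi$ on the homogeneous elements of $R$, with values in $\bR\cup\{+\infty\}$, which satisfy \eqref{eq-filt}, \eqref{eq-J}, $\psi|_{k^*}=0$ and $\psi(s^j)=j\psi(s)$. If $\psi(u)<\infty$, put
\[
\psi_u(s)=\lim_{j\to\infty}\big(\psi(u^js)-j\psi(u)\big).
\]
The sequence is non-decreasing, so $\psi_u\ge\psi$. The function $\psi_u$ has all the listed properties. For \eqref{eq-J} this follows from $J(u^js_0,\dots,u^js_n)=u^{jr(n+1)}J(s)$. Moreover $\psi_u(us)=\psi(u)+\psi_u(s)$.

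Let $\mathcal P$ be the set of those $\psi$ that also satisfy $\psi(ts)=\chi(t)+\psi(s)$ for all $s$. It contains $\chi_t$, and it is stable under suprema of chains and under $\psi\mapsto\psi_u$. Take a maximal element $\psi$. Then $\psi_u=\psi$ whenever $\psi(u)<\infty$. So $\psi$ is additive on products.

{\it Step 3.} The elements with $\psi=+\infty$ span a homogeneous prime ideal $\mathfrak p$ with $t\notin\mathfrak p$. Suppose $\mathfrak p\ne0$. Choose a smooth closed point $z$ of the subvariety $V(\mathfrak p)\subsetneq X$ with $t(z)\ne0$. Then $X$ is smooth at $z$ and $z\notin{\rm Supp}\,\Delta$. For $m\gg1$ there are $s_0,\dots,s_n\in R_m$, with $s_0(z)\ne0$ and $s_1\in\mathfrak p$, such that the $s_i/s_0$ are local coordinates at $z$. So $J(s)$ does not vanish at $z$. But \eqref{eq-J} gives $J(s)\in\mathfrak p$, a contradiction.

Hence $\psi=w+c\deg$ for a valuation $w$ and a constant $c$. For this function \eqref{eq-J} reads $-w(b_x)/r+c\le a$. Every coordinate system has the form $(s_i/s_0)$, so $A(w)+c\le a$. If $\alpha(X,\Delta)>0$, then $T(w)<\infty$ and $\bfQ(\cF)\ge e^{-c}\bfQ(w)$. This gives \eqref{eq-key}.
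\end{proof}

\begin{rem}\label{rem-equiv}
We will need two variants.

First, the proof applies to a filtration of a graded subalgebra $G\subset R$ that is stable under the Wronskians and under $J$, if $R$ is finite over $G$ with the same fraction field. One takes $t_0\in G$ vanishing also on the non-normal locus of $\Proj G$.

Second, if a torus preserves all the data, then $w$ can be chosen invariant. Take for $t$ an eigenvector, allow only invariant $\psi$, and form $\psi_u$ only for eigenvectors $u$. A maximal $\psi$ is additive on products of eigenvectors. By Gauss's lemma it is then additive on all products.
\end{rem}

\subsection{Specialization}

\begin{lem}\label{lem-spec}
Let $\cO\supset k$ be a valuation ring with residue field $k$. Let $\psi$ be a $[0,+\infty]$-valued function on the homogeneous elements of $\cO\otimes_kR$ that satisfies \eqref{eq-filt} and \eqref{eq-adm}, with $\Wr_\ell$ extended $\cO$-multilinearly. For $\bar s\in R_m$ set
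\[
\ord_\cF(\bar s)=\sup\{\psi(s);\ s\in\cO\otimes R_m\text{ reduces to }\bar s\}.
\]
If $\ord_\cF(\bar s)\le Cm$ for all $\bar s\ne0$, then $\cF$ is an $a$-admissible filtration.
\end{lem}

\begin{proof}
Sums, products and Wronskians commute with reduction.
\end{proof}

Since $k$ is algebraically closed, every field containing $k$ has a valuation ring $\cO\supset k$ with residue field $k$, by Chevalley's extension theorem.

\section{The minimizing valuation}

Until the end of section \ref{sec-fg} we assume $\alpha(X,\Delta)>0$. Let $h_0$ be the infimum of $\tbeta$ over all of $\Val(X)$. It is finite by Proposition \ref{prop-alpha}.

\subsection{Existence}

\begin{lem}\label{lem-fujita}
There are $m_0$ and $C$ such that for all $v$ with $A(v)<\infty$ and all $q,m,\lambda$,
\[
\dim\cF_v^{q\lambda}R_{qm}\le q^n\dim\cF_v^{\lambda-CA(v)}R_{m+m_0}.
\]
\end{lem}

\begin{proof}
Fix a coordinate system $x$. Write $s\in R_{qm}$ as $\sum_bx^bs_b^q$, where $0\le b_i<q$ and the $s_b$ are rational sections of $mL$. By Lemma \ref{lem-taylor}(2), every valuation $u$ satisfies
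\begin{equation}\label{eq-sb}
u(s_b)\ge u(s)/q-n\delta_x(u)-\sum_i|u(x_i)|\ge u(s)/q-CA(u).
\end{equation}
Here we used \eqref{eq-A} and $T\le A/\alpha$. The $s_b$ are regular on the open set where $x$ is an \'etale map to $\mathbb G_m^n$. Along the finitely many prime divisors outside this set, \eqref{eq-sb} bounds their poles independently of $s,q,m$. So there is a fixed $0\ne t\in R_{m_0}$ with $ts_b\in R_{m+m_0}$. The map $s\mapsto(ts_b)_b$ is semilinear and injective. Now use \eqref{eq-sb} with $u=v$.
\end{proof}

\begin{prop}
The infimum $h_0$ is attained.
\end{prop}

\begin{proof}
Take $v_i$ with $\tbeta(v_i)\to h_0$. Then $A(v_i)$ and $T(v_i)$ are bounded. All limits in $i$ are taken along a non-principal ultrafilter. Let $\Omega$ be the corresponding ultrapower of $k$, and put $a=\lim A(v_i)$. An element of $\Omega\otimes R_m$ is the class of a sequence $s=(s_i)$ in $R_m$. Set $\psi(s)=\lim v_i(s_i)$. This satisfies \eqref{eq-filt} and \eqref{eq-adm}. A sequence of bases adapted to the $v_i$ gives a basis adapted to $\psi$. So the jumping numbers of $\psi$ are the limits of those of the $v_i$.

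Choose a valuation ring $\cO$ of $\Omega$ with residue field $k$, and define $\cF$ as in Lemma \ref{lem-spec}. A subspace of $\Omega\otimes R_m$ meets $\cO\otimes R_m$ in a direct summand, so reduction preserves its dimension. Thus $\cF$ has the same jumping numbers as $\psi$, and it is $a$-admissible.

Let $\lambda_j(v_i)$ be the jumping numbers of $v_i$ on $R_{m+m_0}$. Letting $q\to\infty$ in Lemma \ref{lem-fujita}, we get a constant $C'$ with
\[
1-\bfQ(v_i)=\int_0^\infty e^{-t}\,\DHM_{v_i}([t,\infty))\,dt
\le\frac{n!}{Vm^n}\sum_j\Big(1-e^{-(\lambda_j(v_i)+C')/m}\Big).
\]
Take the limit in $i$, and then let $m\to\infty$. This gives $\bfQ(\cF)\le\lim\bfQ(v_i)$. By \eqref{eq-key} there is $w$ with $\tbeta(w)\le h_0$.
\end{proof}

\subsection{Uniqueness}

Write $\hat\cF_v=\cF_v(-A(v))$, so that $\bfQ(\hat\cF_v)=e^{\tbeta(v)}$.

\begin{prop}\label{prop-unique}
On each sublevel set of $\tbeta$ there is a constant $C$ such that
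\[
d_1(\hat\cF_v,\hat\cF_w)^2\le C\big(e^{\tbeta(v)}+e^{\tbeta(w)}-2e^{h_0}\big).
\]
In particular the minimizer of $\tbeta$ is unique.
\end{prop}

\begin{proof}
Let $\cF$ be the filtration \eqref{eq-geod} for $v,w$ with coefficients $\frac12,\frac12$, and put $a=\frac12(A(v)+A(w))$. A basis $(s_i)$ of $R_m$ adapted to $v$ and $w$ is adapted to $\cF$, with $\ord_\cF(s_i)=\frac12(v(s_i)+w(s_i))$. Put $\lambda_i=v(s_i)/m-A(v)$ and $\mu_i=w(s_i)/m-A(w)$. Then
\[
\lim_m\frac1{N_m}\sum_i\big(e^{-\lambda_i/2}-e^{-\mu_i/2}\big)^2=e^{\tbeta(v)}+e^{\tbeta(w)}-2e^a\bfQ(\cF).
\]
By Lemma \ref{lem-adm} and \eqref{eq-key}, $e^a\bfQ(\cF)\ge e^{h_0}$. The $\lambda_i$ and $\mu_i$ are uniformly bounded, so the estimate follows from the Cauchy-Schwarz inequality. Uniqueness follows from Lemma \ref{lem-elem}(3).
\end{proof}

\subsection{Quasi-monomiality}

\begin{prop}\label{prop-qm}
A valuation $v$ that is not Abhyankar does not minimize $\tbeta$.
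\end{prop}

\begin{proof}
We may assume $A(v)<\infty$. We will enlarge $\cF_v$, at a cost of $n\epsilon$ in admissibility, so that $\log\bfQ$ drops by more than $n\epsilon$. Choose $\sigma\in R_r$ with $v(\sigma)=0$, and identify $R_m$ with $\sigma^{-m/r}R_m\subset K$. Let $\Gamma$ and $\kappa$ be the value group and the residue field of $v$. Let $\cO\subset\cO_v$ be the preimage of a valuation ring of $\kappa$ with residue field $k$. It is a valuation ring of $K$.

{\it Step 1.} Since $N_m\sim Vm^n/n!$, we can fix $q$ and $m$ with
\begin{equation}\label{eq-qm}
N_m>q^{n-1},\qquad q/m>2n(n+1)e^{T(v)+1}.
\end{equation}
As $v$ is not Abhyankar, $[\Gamma:q\Gamma]\,[\kappa:\kappa^q]\le q^{n-1}$. Let $(s_i)$ be a basis of $R_m$ adapted to $v$. More than $[\kappa:\kappa^q]$ of the values $v(s_i)$ lie in one class modulo $q\Gamma$. Multiply these $s_i$ by $q$-th powers to make their values equal. The residues of their ratios are then linearly dependent over $\kappa^q$. So there are $c_i\in K$, not all zero, and numbers $\lambda$ and $\gamma>0$, such that
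\[
v(c_i^qs_i)=\lambda\ \text{ if }c_i\ne0,\qquad v\Big(\sum_ic_i^qs_i\Big)\ge\lambda+\gamma .
\]
After dividing by one of the $c_i$, we may assume that all of them lie in $\cO$ and one equals $1$. The element $s=\sum c_i^q\otimes s_i\in\cO\otimes R_m$ has reduction $\bar s\ne0$. Only those $s_i$ for which $c_i$ is a unit occur in $\bar s$. Hence $v(\bar s)=\lambda$.

{\it Step 2.} Fix $\epsilon>0$ with $\epsilon q/2\le\min\{\gamma,m\}$. By Lemma \ref{lem-taylor}(3) there is a coordinate system $x$ with
\begin{equation}\label{eq-half}
v(\theta^{(a)}f)\ge v(f)-\epsilon|a|/2\qquad\text{for all }a,f.
\end{equation}
Define a ring homomorphism $\Phi:\cO\otimes_kK\to K[[Z]]$ by $\Phi(c\otimes f)=c\,\tau(f)$. If $\Phi(g)=\sum g_aZ^a$, set
\[
\psi(g)=\min_a\big(v(g_a)+\epsilon|a|\big).
\]
By \eqref{eq-half} the terms tend to $+\infty$. So $\psi$ is the pull-back of a Gauss valuation, and $\psi(c\otimes f)=v(c)+v(f)$. Let $\theta^{(a)}$ act on the second factor. Then $\Phi\circ\theta^{(a)}=(1+Z)^a\partial_Z^{(a)}\circ\Phi$, so $\psi(\theta^{(a)}g)\ge\psi(g)-\epsilon|a|$. By \eqref{eq-Wr}, $\psi$ satisfies \eqref{eq-adm} on $\cO\otimes R$ with the constant $A(v)+n\epsilon$.

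{\it Step 3.} We check the bound required in Lemma \ref{lem-spec}. The constants here may depend on $v$, $x$ and $\epsilon$. Fix a basis of $K$ over $k(x)$. As $R$ is generated by $R_r$, there is $0\ne g\in k[x]$ such that, for every $f\in\cO\otimes R_M$, multiplication by $g^{M/r}f$ has a matrix with entries in $\cO[x]$ of degree $O(M)$. Let $P=\sum p_b\otimes x^b$ be its determinant. All coefficients of the characteristic polynomial have $\psi\ge-O(M)$. So the Cayley-Hamilton identity gives $\psi(f)\le\max\{\psi(P),0\}+O(M)$.

If $f$ has nonzero reduction, then so does $P$, and some $p_b$ is a unit. We have $\Phi(P)=\sum p_bx^b(1+Z)^b$. The Gauss valuation that gives the $Z_i$ the value $0$ is invariant under $Z_i\mapsto Z_i-1$. Therefore
\[
\psi(P)\le\min_bv(p_bx^b)+\epsilon\deg P\le O(M).
\]
Lemma \ref{lem-spec} now gives an $(A(v)+n\epsilon)$-admissible filtration $\cF$ with $\ord_\cF\ge v$.

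{\it Step 4.} Modulo $(Z_1^q,\dots,Z_n^q)$ we have $\tau(c_i^q)\equiv c_i^q$, and hence $\Phi(s)\equiv\tau(\sum c_i^qs_i)$. So the terms of $\Phi(s)$ with all $a_i<q$ have value at least $\lambda+\gamma$. The other terms have $|a|\ge q$, and by \eqref{eq-half} their value is at least $\lambda+\epsilon q/2$. Thus $\ord_\cF(\bar s)\ge v(\bar s)+\epsilon q/2$. By \eqref{eq-key}, Lemma \ref{lem-elem}(2) and \eqref{eq-qm},
\[
h_0\le\tbeta(v)+n\epsilon-\frac{e^{-T(v)-1}}{n+1}\cdot\frac{\epsilon q}{2m}<\tbeta(v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The first assertion is Proposition \ref{prop-alpha}. We have found a unique minimizer $v_*$, and it is quasi-monomial by Proposition \ref{prop-qm} and Theorem \ref{thm-KK}. Approximating its weights by rational numbers gives divisorial valuations $v'$ with $(1-\epsilon)v_*\le v'\le(1+\epsilon)v_*$ on $R$. By \eqref{eq-adapted}, $A(v')\to A(v_*)$. Hence $h_0=h(X,\Delta)$ and $\LNA(\cF_{v_*})\le A(v_*)$.

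For any filtration $\cF$ and any divisorial $v$ we have $\ord_\cF\le v+\phi_\cF(v)\deg$. So
\begin{equation}\label{eq-Hlower}
A(v)+\phi_\cF(v)+\log\bfQ(\cF)\ge\tbeta(v)\ge h_0 .
\end{equation}
Thus $\HNA\ge h_0$, with equality at $\cF_{v_*}$.

Suppose $\HNA(\cF)=h_0$, and shift $\cF$ so that $\LNA(\cF)=0$. Choose divisorial $v_i$ with $\eta_i=A(v_i)+\phi_\cF(v_i)\to0$. By \eqref{eq-Hlower}, $\tbeta(v_i)\to h_0$. The filtrations $\hat\cF_{v_i}(\eta_i)$ are uniformly linearly bounded, they dominate $\cF$, and their invariants $\bfQ$ tend to $\bfQ(\cF)$. So they tend to $\cF$ for $d_1$. By Proposition \ref{prop-unique} they also tend to $\hat\cF_{v_*}$. Hence $\cF$ is equivalent to $\hat\cF_{v_*}$. If $\cF$ is special, it is a shift of some $\cF_v$, and Lemma \ref{lem-elem}(3) gives $v=v_*$.
\end{proof}

\section{Initial terms and K-semistability}\label{sec-initial}

\subsection{The normalized central fibre}

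Let $v$ be quasi-monomial, with value group $\Gamma\cong\bZ^\rho$ and residue field $\kappa$. Write
\[
G=\gr_vR=\bigoplus_{m,\lambda}G_{m,\lambda},\qquad K'=\Frac(\gr_vK)\cong\kappa(z_1,\dots,z_\rho).
\]
From now on a bar denotes the initial form with respect to $v$. The torus $\bT$ with character group $\Gamma$ acts on $G$ and $K'$, and $\xi$ denotes the inclusion $\Gamma\subset\bR$. If $x$ is adapted to $v$, then $\bar x$ is a coordinate system of $K'$.

\begin{lem}\label{lem-perturb}
Let $w$ be a $\bT$-invariant divisorial valuation of $K'$. There are valuations $v_\epsilon$, $0\le\epsilon\ll1$, with $v_0=v$ and with a common adapted coordinate system, such that each $f\in K^*$ satisfies $v_\epsilon(f)=v(f)+\epsilon w(\bar f)$ for all sufficiently small $\epsilon$.
\end{lem}

\begin{proof}
The map $\nu(f)=(v(f),w(\bar f))$ is a valuation with values in $\bR^2$, ordered lexicographically. It is the composite of $v$ with $w|_\kappa$, so it is Abhyankar. Apply Theorem \ref{thm-KK} to $\nu$, and complete the parameters to \'etale coordinates by adding units. Let $v_\epsilon$ be the monomial valuation with weights $v(x_i)+\epsilon w(\bar x_i)\ge0$. The formula follows by writing $f\in\cO_y$ as a finite sum of units times distinct monomials.
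\end{proof}

For the rest of this section assume that $G$ is finitely generated. After enlarging $r$, it is generated by $G_r$. Let $W$ be the normalization of $\Proj G$, and let $rL_W$ be the pull-back of $\cO(1)$. Then $k(W)=K'$. For $x$ adapted to $v$, the initial form $\bar b_x$ is a rational section of $-rL_W$. Set
\[
\Delta_W=\tfrac1r\dv(\bar b_x)-\dv(\dlog\bar x).
\]
This divisor is $\bT$-invariant. We identify $r(K_W+\Delta_W)$ with $-rL_W$ so that $b_{\bar x}=\bar b_x$.

\begin{lem}\label{lem-different}
The divisor $\Delta_W$ is effective and independent of $x$. For nonzero $s_j\in R_m$, the Wronskian of the $\bar s_j$ on $(W,\Delta_W)$ is the class of $\Wr_\ell(s_1,\dots,s_{d_\ell})$ in the piece of $G$ of weight $\sum_jv(s_j)-e_\ell A(v)$.
\end{lem}

\begin{proof}
Since $\delta_x(v)=0$, the operators $\theta^{(a)}$ do not decrease $v$. They induce operators on $\gr_vK$. By the uniqueness of the Taylor map, these are the operators $\theta^{(a)}$ of the coordinates $\bar x$. If $y$ is also adapted, the initial form of $\dlog y/\dlog x$ is therefore $\dlog\bar y/\dlog\bar x$. This proves independence of $x$. The statement on Wronskians, regarded for now as rational sections, follows from \eqref{eq-Wr} and \eqref{eq-adapted}. In particular they preserve $G$.

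Let $g\ne0$ be a homogeneous element of the conductor of $G$ in the section ring of $L_W$. For $s'_j\in H^0(W,mL_W)$, the section $g^{d_\ell}\Wr_\ell(s'_j)=\Wr_\ell(gs'_j)$ is regular. Let $P\subset W$ be a prime divisor. For $m\gg1$ we can choose the $s'_j$ to generate the $\ell$-jets at the generic point of $P$. This gives $d_\ell\ord_P(g)+e_\ell\,{\rm coeff}_P\Delta_W\ge0$. Let $\ell\to\infty$.
\end{proof}

The same argument with $1$-jets shows that $J$ preserves $G$: one expands the $r$-th power into products of $r$ determinants of eigenvectors, and each product is the class of a regular section on $X$. If $\Delta=0$ and $\cF_v$ is special in the sense of \cite{HL}, then $L_W\sim_\bQ-K_W$. Since $\Delta_W$ is effective, it is then zero.

Let $\cF'$ be a $\bT$-invariant filtration of $G$. Take an adapted basis of $G_m$ consisting of eigenvectors, with weights $\lambda_i$ and orders $\mu_i$. Set
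\[
S_\xi(\cF')=\lim_m\frac{\sum_ie^{-\lambda_i/m}\mu_i/m}{\sum_ie^{-\lambda_i/m}}.
\]
The limit exists: it is a weighted average of the concave transform of $\cF'$ on an Okounkov body compatible with $\bT$. This description, for which see \cite{BC} and \cite[section 2]{HL}, does not involve the characteristic. Let $\cF'_m$ be the filtration of $\bigoplus_jG_{jm}$ generated by $\cF'$ in degree $m$. As $m$ becomes more divisible, its concave transform increases almost everywhere to that of $\cF'$. Hence
\begin{equation}\label{eq-Sm}
S_\xi(\cF'_m)\to S_\xi(\cF').
\end{equation}
The codimension of $G_m$ in $H^0(W,mL_W)$ is $O(m^{n-1})$. So for a valuation $w$ on $W$, either ring can be used to compute $S_\xi(w)$.

\begin{defn}\label{def-Kss}
$(W,\Delta_W,\xi)$ is K-semistable if $A_{W,\Delta_W}(w)\ge S_\xi(w)$ for every $\bT$-invariant divisorial valuation $w$ on $W$.
\end{defn}

In characteristic zero this is the valuative criterion recalled in \cite[section 2]{HL}.

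\subsection{Proof of Theorem \ref{thm-semi}}

We write $A_W$ for $A_{W,\Delta_W}$.

\begin{lem}\label{lem-Sadm}
If $(W,\Delta_W,\xi)$ is K-semistable, then $S_\xi(\cF')\le a$ for every $\bT$-invariant $a$-admissible filtration $\cF'$ of $G$.
\end{lem}

\begin{proof}
By Remark \ref{rem-equiv} there is an invariant valuation $w$ with $\ord_{\cF'}\le w+c\deg$ and $A_W(w)+c\le a$. It is a Gauss extension of $w|_\kappa$ to $\kappa(z)$. For coordinates $y$ of $\kappa$ we have $\delta_y(w|_\kappa)\le\delta_{(y,z)}(w)<\infty$. So $y$ can be chosen with $\delta_y(w|_\kappa)$ arbitrarily small. Approximate $w|_\kappa$ by Lemma \ref{lem-approx}, and take the Gauss extension that gives the $z_j$ rational values close to $w(z_j)$. This is an invariant divisorial valuation $w'$ close to $w$. By Lemma \ref{lem-taylor}(1), $\delta_{(y,z)}(w')$ is small. Hence $w$ is a limit of such $w'$ with $\limsup A_W(w')\le A_W(w)$.

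For fixed $m$ we have $\ord_{\cF'}\le w'+(c+o(1))m$ on $G_m$. Therefore
\[
S_\xi(\cF'_m)\le S_\xi(w')+c+o(1)\le A_W(w')+c+o(1)\le a+o(1).
\]
Now use \eqref{eq-Sm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-semi}]
Assume first that $v=v_*$. Let $w$ be an invariant divisorial valuation on $W$, and take $v_\epsilon$ and $x$ from Lemma \ref{lem-perturb}. Choose $\sigma\in R_r$ that minimizes $(v(\sigma),w(\bar\sigma))$ lexicographically, and put $c=w(\bar\sigma)/r$. For small $\epsilon$, $\sigma$ does not vanish at the centre of $v_\epsilon$. So each rational section $s$ of degree $m$ satisfies
\begin{equation}\label{eq-veps}
v_\epsilon(s)=v(s)+\epsilon(w(\bar s)-cm)\qquad\text{for small }\epsilon .
\end{equation}
Applying this to $b_x$, and using \eqref{eq-adapted} and $-w(\bar b_x)/r\le A_W(w)$, we get
\[
A(v_\epsilon)\le A(v)+\epsilon(A_W(w)-c).
\]

Fix $m$, and let $\cF'=\cF_w$. Choose $s_i\in R_m$ whose initial forms are a basis of $G_m$ adapted to $w$. Take $\epsilon$ so small that \eqref{eq-veps} holds for all $s_i$. It then holds for all monomials in the $s_i$. For $M\in m\bN$, choose monomials in the $\bar s_i$, in decreasing order of their $w$-values, to form a basis of $G_M$. Their $w$-values are the jumping numbers of $\cF'_m$. The corresponding monomials in the $s_i$ are a basis of $R_M$ adapted to $v$. Using this basis to bound $\bfQ(v_\epsilon)$ from above, we obtain
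\[
\tbeta(v)\le\tbeta(v_\epsilon)\le\tbeta(v)+\epsilon\big(A_W(w)-S_\xi(\cF'_m)\big)+O(\epsilon^2).
\]
So $A_W(w)\ge S_\xi(\cF'_m)$, and \eqref{eq-Sm} gives K-semistability.

Conversely, assume K-semistability, and let $u\in\Val(X)$ have $A(u)<\infty$. Let $\cF'^\mu G_m$ be spanned by the initial forms of $\cF_u^\mu R_m$. This is an invariant filtration with the same jumping numbers as $\cF_u$. By Lemmas \ref{lem-adm} and \ref{lem-different} it is $A(u)$-admissible. By Lemma \ref{lem-different}, the filtration $\cF''$ that gives $G_{m,\lambda}$ the order $-\lambda$ is $(-A(v))$-admissible. Jensen's inequality and Lemma \ref{lem-Sadm} give
\[
\log\bfQ(u)-\log\bfQ(v)\ge-S_\xi(\cF')-S_\xi(\cF'')\ge-A(u)+A(v).
\]
So $v=v_*$.

Finally, let $u$ be any divisorial valuation on $W$. Passing to the components of lowest weight turns $\cF_u$ into an invariant $A_W(u)$-admissible filtration of $G$, with the same jumping numbers. Lemmas \ref{lem-Sadm} and \ref{lem-elem}(1) give
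\[
A_W(u)\ge e^{-T(v)}\int\lambda\,\DHM_u\ge\frac{e^{-T(v)}}{2n}\,T(u).\qedhere
\]
\end{proof}

\section{Finite generation}\label{sec-fg}

In this section $v=v_*$ and $G=\gr_vR$. We may assume that $v$ is non-trivial. Fix $\sigma\in R_r$ with $v(\sigma)=0$. By Theorem \ref{thm-KK}, $v$ is monomial in parameters $x_1,\dots,x_\rho$ with $\bQ$-linearly independent weights $\xi=(\xi_1,\dots,\xi_\rho)$.

\subsection{Finite determinacy of the minimizer}

\begin{lem}\label{lem-degree}
There are $y_1,\dots,y_N\in K^*$ and $C>0$ with the following property. For every $0\ne s\in R_M$, the function $s/\sigma^{M/r}$ is a linear combination of monomials $y^b$ with $|b|\le CM$ and $v(y^b)\ge v(s)$.
\end{lem}

\begin{proof}
Let $\Spec B$ be a smooth affine neighbourhood of the centre in Theorem \ref{thm-KK}, such that $\sigma^{-1}R_r\subset B$ and $(x_1,\dots,x_\rho)$ is a prime ideal of $B$. Then the valuation ideals of $B$ are generated by monomials in the $x_i$. Choose algebra generators $y_j$ of $B$ that include the $x_i$ and a basis of $\sigma^{-1}R_r$. Give the variable $Y_j$ the weight $v(y_j)$. Let $I$ be the kernel of $k[Y]\to\gr_vB$, $Y_j\mapsto\bar y_j$.

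Take a weight-homogeneous Gr\"obner basis $(g_i)$ of $I$ for an order refining the degree. We can write $g_i(y)=h_i(y)$, where all monomials of $h_i$ have weight at least ${\rm wt}(g_i)+\eta$, for a fixed $\eta>0$. Let $D$ bound the degrees of the $h_i$.

Write $s/\sigma^{M/r}=P(y)$ with $\deg P\le M$. Suppose that the part $P_0$ of lowest weight has weight less than $v(s)$. Then $P_0\in I$, so $P_0=\sum a_ig_i$ with weight-homogeneous $a_i$ and $\deg(a_ig_i)\le\deg P_0$. Replace $P_0$ by $\sum a_ih_i$. This preserves the condition $\deg\le M+(D/\eta)\,{\rm wt}$ on the monomials of $P$. The possible weights form a discrete set, so the process stops. At the end all weights are at least $v(s)$, and all degrees are at most $M+(D/\eta)MT(v)+D$.
\end{proof}

By the lemma, $G$ is a graded linear series on a projective model of $K'$, and it is birational. Let $G^{[m]}\subset G$ be the subalgebra generated by $G_m$. Fujita approximation for graded linear series (\cite{LM,KaK}) gives
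\begin{equation}\label{eq-etam}
\eta_m:=1-\lim_j\frac{\dim G^{[m]}_{jm}}{N_{jm}}\longrightarrow0\qquad(m\to\infty).
\end{equation}

\begin{prop}\label{prop-det}
There is $m>0$ with the following property. If $w\in\Val(X)$ and $c\in\bR$ satisfy $w+cm\ge v$ on $R_m$ and $A(w)+c\le A(v)$, then $w=v$ and $c=0$.
\end{prop}

\begin{proof}
Write $y_j=u_j/u_0$ with $u_j\in R_{m_0}$, and take $m$ divisible by $m_0$. The constants $C_i>0$ below do not depend on $m$, $w$ or $c$.

The function $\mu=w+c\deg-v$ is additive on products. So it is non-negative on $R_r$ and $R_{m_0}$ as well as on $R_m$. Evaluating it on a section with $w=0$ shows $c\ge0$. Thus $A(w)$ and $c$ lie in $[0,A(v)]$, and $|\mu|\le C_1\deg$. Put $\gamma=\max_j\mu(u_j)$, and let $u$ be a section among the $u_j$ that attains it. Then $|w(y_j)-v(y_j)|\le\gamma$. Lemma \ref{lem-degree} gives
\begin{equation}\label{eq-mulower}
\mu\ge-C\gamma\deg .
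\end{equation}

For $M\in m\bN$, choose monomials in a $v$-adapted basis of $R_m$ whose initial forms are a basis of $G^{[m]}_M$. Let $U_M$ be their span. Then $\mu\ge0$ on $U_M\setminus0$. If $M\in2m\bN$, it follows that $\mu\ge\gamma M/(2m_0)$ on the nonzero elements of $u^{M/(2m_0)}U_{M/2}$.

Let $(s_i)$ be a basis of $R_M$ adapted to $v$ and $w$. For any $\lambda$, we have $\mu<\lambda$ on all nonzero combinations of the $s_i$ with $\mu(s_i)<\lambda$. Now count dimensions. At most $N_M-\dim U_M$ of the $\mu(s_i)$ are negative, and at least $\dim U_{M/2}$ of them are at least $\gamma M/(2m_0)$. Together with \eqref{eq-mulower} this gives
\begin{align*}
0\le e^{\tbeta(w)}-e^{\tbeta(v)}&\le e^{A(v)}\lim_M\frac1{N_M}\sum_ie^{-v(s_i)/M}\big(e^{-\mu(s_i)/M}-1\big)\\
&\le\big(C_2\eta_m-C_3(1-\eta_m)\big)\gamma .
\end{align*}
By \eqref{eq-etam} we can choose $m$ so that the last bracket is negative. Then $\gamma=0$ and $\tbeta(w)=\tbeta(v)$. So $w=v$ by uniqueness, and then $c=0$.
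\end{proof}

\subsection{Proof of Theorem \ref{thm-fg}}

The only input from the MMP is the following statement.

\begin{quote}
$({\rm F}_n)$ Let $(X,\Delta')$ be an $n$-dimensional klt log Fano pair, $H$ a Cartier divisor on $X$, and $E_1,\dots,E_N$ prime divisors over $X$ with $A_{X,\Delta'}(E_i)<1$. Then the algebra
\[
\bigoplus_{m\in\bN,\ b\in\bN^N}\{s\in H^0(X,mH);\ \ord_{E_i}(s)\ge b_i\text{ for all }i\}
\]
is finitely generated.
\end{quote}

As in \cite[Corollaries 1.3.2 and 1.4.3]{BCHM}, it is obtained by extracting the $E_i$ on a variety of Fano type, and then using finiteness of models and base point freeness. These results are known for $n\le2$ \cite{Tan}, and for $n=3$, $p>5$ \cite{HX,Bir,BW}. So $({\rm F}_n)$ holds in these cases. Log resolutions exist for $n\le3$ \cite{CP}, so klt implies $\alpha>0$ there. Theorem \ref{thm-fg} thus follows from Theorem \ref{thm-semi} and the next result.

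\begin{thm}
If $\alpha(X,\Delta)>0$ and $({\rm F}_n)$ holds, then $G$ is finitely generated.
\end{thm}

\begin{proof}
Fix $m$ as in Proposition \ref{prop-det} and a basis $(s_j)$ of $R_m$ adapted to $v$.

{\it Step 1.} We show that for small $\eta>0$ there is an effective $D\sim_\bQ L$ with
\begin{equation}\label{eq-D}
v(D)\ge(1-\eta)A(v),\qquad w(D)\le(1+2\eta)A(w)\quad\text{for all }w.
\end{equation}
Let $A(w)<\infty$. Proposition \ref{prop-det}, applied to $tw$, gives
\[
tA(w)+\frac1m\max_j\big(v(s_j)-tw(s_j)\big)\ge A(v)\qquad\text{for all }t\ge0 .
\]
By separation of convex sets in $\bR^2$, some convex combination of the points $(v(s_j),w(s_j))/m$ has first coordinate at least $A(v)$ and second coordinate at most $A(w)$. Round its coefficients to get a monomial in the $s_j$, and use $T\le A/\alpha$. We find $M$, independent of $w$, such that $U=\cF_v^{(1-\eta)MA(v)}R_M$ contains a section with $w\le(1+\eta)MA(w)$.

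Let $MD$ be the average of the divisors of $j$ elements of $U$ in linear general position. For each $w$, fewer than $\dim U$ of them fail to attain the minimum of $w$ on $U$. So $w(D)\le(1+\eta)A(w)+T(w)\dim U/j$. This gives \eqref{eq-D} for $j\gg1$.

{\it Step 2.} Let $v_\zeta$ be the monomial valuation with weights $\zeta$. Since the $\xi_i$ are $\bQ$-linearly independent, the functions $v_\zeta(s_j)$ and $A(v_\zeta)=-v_\zeta(b_x)/r$ are linear on an open convex cone containing $\xi$. Fix a small $\epsilon>0$. By Kronecker's theorem, this cone contains primitive lattice vectors $\zeta_i$ such that $|\zeta_i-\tau_i\xi|<\epsilon$ for some $\tau_i>0$, and $\xi=\sum c_i\zeta_i$ with $c_i>0$. Indeed, choose long lattice vectors whose errors have $0$ in the interior of their convex hull, and then remove common factors.

Write $v_{\zeta_i}=\ord_{E_i}$. With $C$ independent of $\epsilon$, we have $\ord_{E_i}\ge(\tau_i-C\epsilon)v$ on $R$, and $A(E_i)\le\tau_iA(v)+C\epsilon$. By \eqref{eq-D}, $\Delta'=\Delta+(1-2\eta)D$ defines a klt log Fano pair, and
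\[
A_{X,\Delta'}(E_i)\le C(1+A(v))\epsilon+3\eta\tau_iA(v).
\]
This is less than $1$ if we choose first $\epsilon$ and then $\eta$ small enough.

{\it Step 3.} Let $\cF$ be the filtration \eqref{eq-geod} for the $\ord_{E_i}$ and the $c_i$. By the linearity in Step 2, it is $A(v)$-admissible and $\ord_\cF\ge v$ on $R_m$. So by Proposition \ref{prop-det}, every pair $(w,c)$ given by Proposition \ref{prop-key} equals $(v,0)$. Hence
\begin{equation}\label{eq-chi}
\chi_\cF\le v,\qquad\chi_\cF(t_0s)=v(t_0s)\quad\text{for all }s .
\end{equation}
By $({\rm F}_n)$ there are finitely many sections $g_j$ and weights $\lambda_j$ such that $\cF^\lambda R$ is spanned by the monomials in the $g_j$ of weight at least $\lambda$. We have $v(g_j)\ge\lambda_j$. Let $G'\subset G$ be generated by those $\bar g_j$ with $v(g_j)=\lambda_j$.

{\it Step 4.} We claim that $G$ is integral over $G'$. Otherwise some initial form $\bar s$ is not integral, so $1/\bar s$ is not a unit in $G'[1/\bar s]$. Take a normal $\mathbb G_m\times\bT$-equivariant model of $\Frac G$ that is proper over $\Spec G'[1/\bar s]$. A component of the zero divisor of $1/\bar s$ gives an invariant divisorial valuation $\tilde w$ of $\Frac G$, with $\tilde w\ge0$ on $G'$ and $\tilde w(\bar s)<0$.

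Apply Lemma \ref{lem-perturb} to $\tilde w|_{K'}$. For $g\in R_M$ set
\[
\psi_\epsilon(g)=v_\epsilon(g/\sigma^{M/r})+\epsilon M\tilde w(\bar\sigma)/r .
\]
This function satisfies \eqref{eq-filt} and is additive on products. For each $g$ it equals $v(g)+\epsilon\tilde w(\bar g)$ when $\epsilon$ is small. So for small $\epsilon>0$ we have $\psi_\epsilon(g_j)\ge\lambda_j$ for all $j$, and $\psi_\epsilon(s)<v(s)$. The first inequalities imply $\psi_\epsilon\ge\chi_\cF$. By \eqref{eq-chi}, $\psi_\epsilon(t_0s^j)\ge v(t_0s^j)$ for all $j$. For $j\gg1$ this contradicts $\psi_\epsilon(s)<v(s)$.

Thus $G$ is integral over the finitely generated algebra $G'$. The field $\Frac G$ is finitely generated, so it is finite over $\Frac G'$. By the finiteness of integral closure, $G$ is a finite $G'$-module.
\end{proof}

\section{A non-normal optimal degeneration}

We prove Theorem \ref{thm-example} in this section. Let $p\ge3$. By \cite[Theorem 2.1]{Tot} and its proof, there is a smooth projective variety $Y$ of dimension $\nu=2p+1$ with a very ample divisor $H$ such that
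\[
-K_Y\sim2H,\qquad H^1(Y,H)\ne0 .
\]
Put $S_Y=\bigoplus_jH^0(Y,jH)$. Let $f_1,f_2\in H^0(Y,H)$ be general, with divisors $E_1,E_2$. Then $E_1$, $E_2$ and $E_1\cap E_2$ are smooth and irreducible.

As observed in \cite{Bern}, the domain $S_Y/(f_1)$ is not normal. Indeed, it agrees in large degrees with the section ring of $H|_{E_1}$. But if $j$ is maximal with $H^1(Y,jH)\ne0$, then the two rings differ in degree $j+1$.

Choose integers $d>\nu$ and $l\ge\nu p\,H^\nu$, both prime to $p$. Set
\[
S=S_Y[y_0,y_1,y_2]/(y_1^{dl}-f_1,\ y_2^{\,l}-f_2),\qquad X=\Proj S,
\]
where $\deg y_0=\deg y_1=1$, $\deg y_2=d$, and $H^0(Y,jH)$ is placed in degree $jdl$.

{\it Step 1: $X$ is $\bQ$-Fano with $\alpha(X)>0$.} The ring $S$ is finite and free over $S_Y[y_0]$, and it is regular away from the vertex of $S_Y$. So it is normal, and $\dim X=2p+2$. Put $f_0=y_0^{dl}$, and let $X'=\Proj S_Y[f_0]$ be the projective cone over $Y$. Then $X\to X'$ is a Kummer cover of degree prime to $p$. It is ramified along $f_0$, $f_1$, $f_2$ with indices $dl$, $dl$, $l$. Hence $K_X$ is the pull-back of $K_{X'}+\Delta'$, where
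\[
\Delta'=\Big(1-\frac1{dl}\Big)\dv(f_0f_1)+\Big(1-\frac1l\Big)\dv(f_2).
\]
Blowing up the vertex gives a log resolution of $(X',\Delta')$, whose exceptional divisor has log discrepancy $\frac1{dl}+\frac1l>0$. So this pair is klt.

Let $\omega_Y$ be a rational top form on $Y$ with divisor $-E_1-E_2$. By tameness, the form $\omega_Y\wedge\dlog(y_0/y_1)$ on $X$ has divisor $-B$, where $B=\dv(y_0y_1y_2)$. So $-K_X=\cO(d+2)$ is ample, and $R_m=S_{m(d+2)}$. By \eqref{eq-cover} and Proposition \ref{prop-alpha}(3), $\alpha(X)>0$. Using coordinates of the form $(x,y_0/y_1)$, with $x$ a coordinate system of $Y$, we also get
\begin{equation}\label{eq-XB}
A_{X,B}(w)\ge A_{Y,E_1+E_2}(w_Y)\ge0,\qquad\text{where }w_Y=w|_{k(Y)} .
\end{equation}

{\it Step 2: The candidate.} The ring
\[
S'=S/(y_0,y_1)=(S_Y/(f_1))[y_2]/(y_2^{\,l}-f_2)
\]
is a domain of dimension $\nu$. It is not normal, because its ring of $\mu_l$-invariants is $S_Y/(f_1)$. As $y_0,y_1$ is a regular sequence, the $(y_0,y_1)$-adic order defines a valuation $v_0$ with $\gr_{v_0}S=S'[y_0,y_1]$. The central fibre contains the open set $\Spec S'[y_1]$, so it is not normal.

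The valuation $v_0$ lies over the blow-up of $\{f_0=f_1=0\}\subset X'$. By tameness it is an lc place of $(X,B)$, so $A(v_0)=v_0(B)=2$. Counting monomials in $S'[y_0,y_1]$ gives $\int\lambda\,\DHM_{v_0}=2(d+2)/(\nu+2)>2$. So $t\mapsto\tbeta(tv_0)$ has negative derivative at $0$, and by Proposition \ref{prop-alpha} it attains its minimum at some $t>0$. It remains to prove that $v_*=tv_0$.

{\it Step 3: An estimate for eigenvectors.} Let $w=v_*$. By uniqueness, $w$ is invariant under the group $\mathbb G_m\times\mu_l$ that rescales $y_0$ and $y_2$. Every eigenvector in $R_m$ has the form
\[
s=y_0^{i_0}y_1^{i_1}y_2^{i_2}f,\qquad f\in H^0(Y,jH),\quad f|_{E_1}\ne0 .
\]
Take a closed point in the closure of the centre of $w_Y$. Choose local coordinates there that include equations of those $E_i$ that pass through it. We claim that the expansion of $f$ contains a monomial of degree at most $jH^\nu$, which does not involve the equation of $E_1$, and involves that of $E_2$ with exponent at most $j$. To find it, restrict $f$ to $E_1$ if the point lies on $E_1$. If the point lies on $E_2$, then divide by the largest possible power of $f_2$, whose exponent is at most $j$, and restrict to $E_2$. Finally, bound the multiplicity of the remaining divisor by its degree.

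By \eqref{eq-izumi}, \eqref{eq-XB} and the choice of $l$,
\[
w_Y(f)\le j\,w_Y(E_2)+jl\,A_{X,B}(w).
\]
Equivalently, $w(f/f_2^j)\le jl\,A_{X,B}(w)$. Since $f_2=y_2^{\,l}$, we get
\begin{equation}\label{eq-ws}
w(s)\le i_0\,w(y_0)+i_1\,w(y_1)+(i_2+jl)\big(w(y_2)+A_{X,B}(w)\big).
\end{equation}

{\it Step 4: Conclusion.} Take a basis of $R_m$ consisting of eigenvectors and adapted to $w$ and $v_0$. Give $s$ a probability proportional to $e^{-t(i_0+i_1)/m}$, and let $\mathbb E$ denote the upper limit of the expectation as $m\to\infty$. Since $t$ is a critical point, the expectation of $(i_0+i_1)/m$ tends to $2$. The number of basis vectors with given $(i_0,i_1)$ is the dimension of $S'$ in degree $m(d+2)-i_0-i_1$, which is symmetric in $i_0$ and $i_1$. Moreover $i_0+i_1+d(i_2+jl)=m(d+2)$. So the expectations of $i_0/m$, $i_1/m$ and $(i_2+jl)/m$ all tend to $1$. By \eqref{eq-ws},
\[
\mathbb E[w(s)/m]\le w(B)+A_{X,B}(w)=A(w).
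\]
Jensen's inequality gives
\[
\log\bfQ(w)-\log\bfQ(tv_0)\ge2t-\mathbb E[w(s)/m]\ge A(tv_0)-A(w).
\]
So $\tbeta(tv_0)\le\tbeta(v_*)$, and $v_*=tv_0$. The last assertion of Theorem \ref{thm-example} follows from Theorem \ref{thm-main}(2). \qed

\appendix

\section{Appendix: Approximation by divisorial valuations}

\begin{proof}[Proof of Lemma \ref{lem-approx}]
Write $K=k(x)(y)$ with $y\ne0$. Let $P\in k[x,Y]$ be an irreducible equation of $y$, so that $P_Y(x,y)\ne0$. Let $\mathcal G\subset k[x,Y]$ be a finite set of polynomials that do not vanish at $(x,y)$, containing $P_Y$, $Y$ and the $x_i$. It is enough to approximate $v$ on the elements $g(x,y)$, $g\in\mathcal G$.

For a valuation $u$ of $K$, let $\tilde u$ be its Gauss extension to $K[Z]$ with $\tilde u(Z_i)=\epsilon$, and let $\mathcal A_u$ be the completion. Put $x'_i=x_i(1+Z_i)$. By Lemma \ref{lem-taylor}(3), for $f\in K^*$ the series $\tau(f)$ lies in $\mathcal A_v$, and its constant term has strictly smaller value than all other terms. Given $C>0$, a long enough truncation $y_1\in K[Z]$ of $\tau(y)$ therefore has the following properties for $u=v$:
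\begin{itemize}
\item for $g\in\mathcal G$, the constant term $g(x,y)$ of $g(x',y_1)$ has strictly smaller $\tilde u$-value than all other terms;
\item $\tilde u(P(x',y_1))>C$.
\end{itemize}
These are finitely many open conditions on $u$. Divisorial valuations are dense in $\Val(X)$ in any characteristic (see \cite{BoJ2}). So the conditions hold for a $\bQ$-valued divisorial $u$ that is as close to $v$ as we like.

By the first property, $P_Y(x',y_1)$ is a unit of $\mathcal A_u$, and the values of this unit, of $y_1$ and of the $x'_i$ are bounded independently of $C$. So for large $C$, Newton's method gives a root $y'\in\mathcal A_u$ of $P(x',\cdot)$, which is so close to $y_1$ that $\tilde u(g(x',y'))=u(g(x,y))$ for all $g\in\mathcal G$.

Let $v'$ be the restriction of $\tilde u$ to $k(x',y')\cong K$. It lies in the prescribed neighbourhood of $v$. The valuation $\tilde u$ is divisorial on $K(Z)$, and hence on the finite extension $K(Z,y')$. By Abhyankar's inequality, its restriction $v'$ is divisorial too. Finally, the derivation $(1+Z_i)\partial/\partial Z_i$ restricts to $\theta_i$ on $k(x',y')$, and it decreases $\tilde u$ by at most $\epsilon$.
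\end{proof}

\end{document}
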